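\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{bigthm}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1.} \textit{#2}\par\nopagebreak\smallskip}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\PU}{\operatorname{PU}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\en}{\mathsf e}
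\newcommand{\hh}{\mathsf h}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\fr}{\mathfrak r}

\title[A polynomial bound for totally real geodesic surfaces]{A polynomial bound for totally real totally geodesic surfaces in non-arithmetic quotients of the complex two-ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the totally real totally geodesic surfaces of a smooth finite-volume non-arithmetic quotient of the complex two-ball have total area at most a fixed power of its volume. The exponent is absolute. These surfaces are not algebraic, and the linear bound of Hu--Zhang for complex submanifolds does not apply to them. Together, the two bounds make the whole finiteness theorem of Bader--Fisher--Miller--Stover quantitative in complex dimension two.
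\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and main result}
Give the unit ball $\B^n\subset\C^n$ holomorphic sectional curvature $-1$, and let $X=\Gamma\backslash\B^n$ for a torsion-free lattice $\Gamma\subset\PU(n,1)$, $n\geq2$. Non-arithmetic examples are known only for $n=2,3$, and most of them are surfaces: there are twenty-two commensurability classes for $n=2$ in \cite{DPP}, including those of \cite{DM}, and a further one in \cite{Yu}.

A totally geodesic subspace of $\B^n$ of real dimension at least two is either a complex sub-ball or a totally real hyperbolic space. By a \textit{totally geodesic submanifold} of $X$ we mean the image of such a subspace $P$ whose stabilizer $\Gamma_P$ acts on $P$ with finite covolume. Its volume is that of $\Gamma_P\backslash P$.

\begin{theorem}[{\cite[Theorem 1.1]{BFMS}}]\label{thm:known}
If $X$ is non-arithmetic, it has only finitely many maximal proper totally geodesic submanifolds.
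\end{theorem}

The complex submanifolds in this theorem are now well understood. Baldi--Ullmo \cite{BU} proved their finiteness by Hodge theory. Hu--Zhang \cite[Proposition 6.2]{HZ} then showed that the maximal ones have total volume at most $C_n\Vol(X)$, by constructing a Wronskian section that vanishes on their tangent directions. No such section exists for the totally real ones: when $n=2$, a totally real surface is Zariski dense in $X$, and its tangent directions are Zariski dense in $\PP(T_X)$. The proof in \cite{BFMS} passes to a limit of infinitely many submanifolds, and to our knowledge no bound has been given in the totally real case. In real hyperbolic geometry, finiteness is due to \cite{BFMSreal,MM}, and Lindenstrauss--Mohammadi \cite{LM} made it quantitative for hybrid three-manifolds.

We treat the totally real case for all ball quotient surfaces. Let $\mathscr T^{\R}(X)$ be the set of totally real totally geodesic surfaces in $X$.

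\begin{bigthm}\label{thm:main}
There is an absolute constant $C$ such that every smooth finite-volume non-arithmetic ball quotient $X=\Gamma\backslash\B^2$ satisfies
\[
\#\mathscr T^{\R}(X)\leq\sum_{S\in\mathscr T^{\R}(X)}\Area(S)\leq\Vol(X)^{C}.
\]
\end{bigthm}

\noindent\textit{Remark.} The bound does not involve the trace field, the injectivity radius or the spectral gap, and $X$ may have cusps. Combined with \cite{HZ}, it gives an absolute $C'$ such that a ball quotient surface is arithmetic as soon as its totally geodesic surfaces, of either kind, have total area greater than $\Vol(X)^{C'}$. A single large surface suffices. We do not obtain a linear bound, we do not compute $C$, and we prove nothing for $n\geq3$.

\medskip
Theorem \ref{thm:main} follows from a quantitative superrigidity theorem for holomorphic maps, which holds for arithmetic lattices as well. Call a totally real hyperbolic plane in $\B^2$ a \textit{real plane}. Given $\rho:\Gamma\to\PU(2,1)$, call the surface $\Gamma_P\backslash P\in\mathscr T^\R(X)$ \textit{$\rho$-real} if $\rho(\Gamma_P)$ preserves a real plane.

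\begin{bigthm}\label{thm:rigid}
Let $X=\Gamma\backslash\B^2$ be any smooth finite-volume ball quotient. Let $f:\B^2\to\B^2$ be holomorphic and equivariant for a homomorphism $\rho:\Gamma\to\PU(2,1)$. If $f$ is neither constant nor an automorphism, then the $\rho$-real surfaces have total area at most $\Vol(X)^C$, with $C$ absolute.
\end{bigthm}

For example, Theorem \ref{thm:rigid} applies to every nonconstant holomorphic map of ball quotient surfaces that is not a covering. For qualitative statements of this kind, see \cite[Theorems 1.3 \& 1.7]{BFMS} and the work on rich representations in \cite{BMSU,Rich}.

\subsection{Outline of the proof}
As in \cite{BU,HZ}, non-arithmeticity enters through a Galois conjugate and its period map $f$. Each totally real surface supplies a quadric $Q$ without zeros in the ball. Along the surface, $Q\circ f$ decays on average at a rate equal to the mean energy of $f$. Suppose that the total area is large. We show that no quadric can decay so fast.

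The first ingredient is a substitute for the Wronskian of \cite{HZ}. It is the determinant testing whether $f$ sends six points of a real circle into a conic. This determinant depends holomorphically on a complex rotation of the circle, so Jensen's inequality bounds it from below on average (Section \ref{sec:wronskian}).

The second ingredient is that the surfaces equidistribute at a polynomial rate (Section \ref{sec:equi}). We use Ratner's polynomial drift \cite{Ratner}, in the effective form introduced by Einsiedler--Margulis--Venkatesh \cite{EMV}. Their argument needs a uniform spectral gap on the closed orbits, which is unavailable here. We replace it by Chebyshev extrapolation of horocycle averages.

These two ingredients alone lose an exponential. The mean energy is only known to be at least $c/\Vol(X)$, whereas a polynomial area controls only distances of order $\log\Vol(X)$. We therefore use them at bounded distances, to show that the energy cannot be large on any almost invariant region of $X$ (Section \ref{sec:weights}). The hardest regions are those where $f$ is nearly an isometry. It follows that $f$ strongly contracts all but exponentially few long geodesic segments. Few quadrics can then be distinguished along a circle, and an $L^2$ estimate rules them all out at once (Section \ref{sec:proof}).

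\section{The period map and the Wronskian along real circles}\label{sec:wronskian}
In this section we construct $f$, attach quadrics to the surfaces, and bound the decay of these quadrics for a single map. Throughout the paper, $C$ and $c$ are positive absolute constants that may change from line to line.

\subsection{Geometric preliminaries}
Write $\B=\B^2$, $G=\PU(2,1)$, $K=\operatorname U(2)$ and $V=\Vol(X)$. By Chern--Gauss--Bonnet, $V\geq8\pi^2/3$, so constant factors can be absorbed in powers of $V$. Let $\hh$ be the Hermitian form of signature $(2,1)$ and $\omega$ the K\"ahler form. At the origin, $\Delta u=\sum\partial_i\bar\partial_iu$ and $|\nabla u|^2=\sum|\partial_iu|^2$ for real $u$.

Let $H=\operatorname{SO}_0(2,1)$, which preserves $P_0=\B\cap\R^2$, and put $K_H=\operatorname{SO}(2)$. Let $a_t,u_s$ be one-parameter subgroups of $H$ with
\[
a_t0=(\tanh t,0),\qquad a_{-t}u_sa_t=u_{e^ts}.
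\]
We have $\mathfrak g=\mathfrak h\oplus\fr$, where $\fr$ is the irreducible five-dimensional $H$-module. The eigenvalues of $a_t$ on $\fr$ are $e^{jt}$, $|j|\leq2$. A \textit{random element of radius $t$} is $ka_tk'$ with $k,k'$ uniform in $K_H$. Its law is invariant under inversion. Measures on $K$ and on the real circle $S^1\subset\R^2$ have mass one.

Let $\Omega=\Gamma\backslash G$, with Haar probability measure $m$ and a metric induced by a left-invariant, right $K$-invariant metric on $G$. Functions on $X$ are regarded as functions on $\Omega$. We write $\|\varphi\|$ for the supremum of $|\varphi|$ plus its Lipschitz constant.

Let $S_t$ be the mean over spheres of radius $d(0,a_t0)=2t$. Green's formula reads
\begin{equation}\label{eq:green}
S_tu-u=G_t*\Delta u,\qquad G_t\geq0,\qquad \int G_t=\log\cosh t,
\end{equation}
with a radial kernel $G_t$. Its mass is found by taking $u=-\log(1-|z|^2)$, for which $\Delta u=2$.

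Fix a nonempty finite subset of $\mathscr T^\R(X)$, of total area $A$. For each member $\Gamma_P\backslash P$ choose $g\in G$ with $gP_0=P$. Let $\cY\subset\Omega$ be the union of the closed orbits $\Gamma gH$. Its $H$-volume is comparable to $A$. Let $\nu$ be the normalized $H$-volume on $\cY$.

\begin{lemma}\label{lem:thin}
Let $b$ be the distance to the thick part of $X$. The set $\{b\geq r\}$ has measure at most $Ce^{-cr}$ for both $m$ and $\nu$. The injectivity radius of $\Omega$ at $x$ is at least $ce^{-Cb(x)}$. The spectral gap of $\Omega$ is at least $cV^{-2}$.
\end{lemma}

This is standard; see Appendix \ref{appendix}.

\subsection{Galois conjugates and real planes}

\begin{proposition}\label{prop:period}
If $X$ is non-arithmetic, there are $\rho$ and $f$ as in Theorem \ref{thm:rigid}, with $f$ neither constant nor an automorphism, such that every member of $\mathscr T^\R(X)$ is $\rho$-real.
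\end{proposition}

\begin{proof}
We start from \cite[Proposition 2.5]{HZ}, which builds on \cite{BFMS,BU}. It gives a finite-index normal subgroup $\Gamma'$ lifting to $\operatorname{SL}_3$ and an automorphism $\sigma$ of $\C$, nontrivial on the adjoint trace field, with the following property. The $\sigma$-conjugate representation of $\Gamma'$ is Zariski dense, is not unitary, and underlies a polarized complex variation of Hodge structure.

Applying $\sigma$ to $\Gamma\subset\operatorname{PGL}_3(\C)$ gives a faithful representation $\rho$. On an irreducible local system the Hodge filtration is unique up to shift \cite[Proposition 1.13]{Deligne}, and the polarization is unique up to scale. Both are therefore equivariant under all of $\Gamma$. After dualizing if necessary, the top Hodge piece is a line. It defines an equivariant holomorphic map $f:\B\to\PP^2$, whose image is Zariski dense.

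We claim that $f$ has generic rank two; compare \cite{LS} for projective $X$. Otherwise its image is locally a plane curve that is not a line or a conic. Near a general point, such a curve has a lift satisfying
\[
y'''+2\kappa y'+(\kappa'+1)y=0
\]
in a projective arclength. Here $\kappa^3$ is a projective invariant that is rational in the jets of the curve \cite[\S1.4]{OT}. Thus $\kappa^3$ is a meromorphic function on $X$.

If $\kappa^3$ is constant, the curve is an orbit of a one-parameter group. The projective vector fields tangent to it then form a nonzero proper $\rho(\Gamma)$-invariant subspace of $\mathfrak{sl}_3$, which is impossible. If $\kappa^3$ is not constant, it is a rational function, since $X$ has a normal projective compactification by finitely many points \cite{Mok}. Let $Z$ be a component of a general fiber. Along a lift of $Z$, the point $f$ and the germ of the curve at it are constant. The stabilizer of this germ is finite, so $\rho(\pi_1Z)$ is finite. As $\rho$ is faithful and $\Gamma$ is torsion-free, the quasi-projective curve $Z$ lifts to $\B$. This contradicts Liouville's theorem and proves the claim.

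By Griffiths transversality, there are now exactly two Hodge pieces. Hence $f$ takes values in a $\rho(\Gamma)$-invariant ball, which we identify with $\B$. It is not an automorphism, because $\sigma$ moves an adjoint trace.

Finally, by Borel density, $\Gamma_P$ is Zariski dense in the stabilizer of a smooth conic. So is $\rho(\Gamma_P)$, which therefore lifts to an irreducible group preserving $\hh$ and a nondegenerate symmetric form $q$. Write $q(s,s')=\hh(s,\tau s')$ with $\tau$ antilinear. By Schur's lemma $\tau^2$ is a real scalar. It is positive because the dimension is odd, so we may assume $\tau^2=1$. On the fixed space of $\tau$, the form $\hh=q$ is real of signature $(2,1)$. Its negative lines form an invariant real plane.
\end{proof}

\textbf{From now on, $f$ is as in Theorem \ref{thm:rigid}, neither constant nor an automorphism, and the surfaces defining $\nu$ are $\rho$-real.}

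Let $\mathscr F$ be the compact space of holomorphic maps $F:\B\to\B$ with $F(0)=0$, modulo postcomposition with $K$. The group $G$ acts on it by precomposition followed by renormalization. For $x=\Gamma\tilde x\in\Omega$, write
\[
f\circ\tilde x=\gamma_{\tilde x}\circ f_x,\qquad\gamma_{\tilde x}\in G,\quad f_x\in\mathscr F.
\]
If $F=F_1+F_2+\cdots$ is the homogeneous expansion, put
\[
\en=\tr(F_1^*F_1),\qquad J=|\det F_1|^2,\qquad p(z)=\det\bigl(F_1(z),F_2(z)\bigr),
\]
and let $|p|$ be the maximum of $|p(z)|$ on the unit sphere. Taking $F=f_x$ gives functions $\en,J,|p|$ on $X$. By the Schwarz lemma, $\en\leq2$ and $J\leq1$. The cubic form $p$ is the Wronskian of \cite{HZ}. If $J\not\equiv0$, then $|p|$ vanishes identically exactly when the map sends lines to lines, that is, when it is projective.

\begin{lemma}\label{lem:energy}
The mean energy $\bar\en=\int\en\,dm$ is at least $c/V$.
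\end{lemma}

This is the integrality of a Chern number; see Appendix \ref{appendix}.

\subsection{The quadric of a surface}
Let $\cQ$ be the compact set of polynomials $Q$ on $\C^2$ of degree at most two with $Q(0)=1$ and no zero in $\B$. Factoring $Q$ on lines through $0$ gives
\begin{equation}\label{eq:Q}
(1-|z|)^2\leq|Q(z)|\leq4,\qquad|\operatorname{Im}\log Q(z)|\leq\pi.
\end{equation}
By the Schwarz lemma, $\log|Q|$ is then $C$-Lipschitz for the hyperbolic metric.

A real plane $P'$ determines a quadratic form $q$, up to a unit scalar, which agrees with $\hh$ on the real span of $P'$. Write $q_0$ for the form of $P_0$. The function $[s]\mapsto\log|q(s,s)/\hh(s,s)|$ is nonnegative and Lipschitz on $\B$, and it vanishes on $P'$. For $P_0$ it is $\log\bigl(|1-z_1^2-z_2^2|/(1-|z|^2)\bigr)$.

For $x=\Gamma\tilde x\in\cY$ with $\tilde xP_0=P$, take $P'$ to be a fixed real plane preserved by $\rho(\Gamma_P)$. Let $U(x)$ be the value of the above function at $f(\tilde x0)$. Put $q_x=q\circ\gamma_{\tilde x}$, and let $Q_x\in\cQ$ be the normalized affine equation of the conic $q_x=0$. With
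\[
D(F,z)=-\log\bigl(1-|F(z)|^2\bigr),
\]
we have the basic identity
\begin{equation}\label{eq:basic}
U(xh)-U(x)=\log\bigl|Q_x(f_x(h0))\bigr|+D(f_x,h0)\qquad(h\in H).
\end{equation}
The Laplacian of $D(F,\cdot)$ is the energy density of $F$. The left side of \eqref{eq:basic} has $\nu$-mean zero for a random $h$ of given radius, by symmetry.

\subsection{The Wronskian along real circles}
Let $\mathbf m(z)=(1,z_1,z_2,z_1^2,z_1z_2,z_2^2)$. For $|\zeta|<1$ and $\eta\in(S^1)^6$, put
\[
\cW(F,\zeta,\eta)=\det\bigl(\mathbf m(F(\zeta\eta_i))\bigr)_{1\leq i\leq6}.
\]
This is bounded by $C$. For any polynomial $Q$ of degree at most two, a column operation gives
\begin{equation}\label{eq:column}
|Q(0)|\,|\cW(F,\zeta,\eta)|\leq C\max_i|Q(F(\zeta\eta_i))|.
\end{equation}

\begin{proposition}\label{prop:jensen}
For $F\in\mathscr F$ and $1/2\leq r<1$,
\[
\iint\log|\cW(F\circ k,r,\eta)|\,dk\,d\eta\geq\log\bigl(J^{3/2}|p|\bigr)-C.
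\]
\end{proposition}

\begin{proof}
We may assume $J|p|\neq0$. Write $F=F_1(z+\beta(z)+O(z^3))$ with $\beta$ quadratic. We expand $\cW$ in $\zeta$. Removing $F_1$ extracts the factor $(\det F_1)^4$, and rescaling the columns extracts $\zeta^8$. Now replace the last monomial by $z_1^2+z_2^2-1$. This gives
\[
\cW=2(\det F_1)^4\zeta^9\det\bigl(1,z_1,z_2,z_1^2,z_1z_2,\,z\cdot\beta(z)\bigr)_{z=\eta_i}+O(\zeta^{10}),
\]
where $z\cdot\beta=z_1\beta_1+z_2\beta_2$. On $S^1$, the first five functions span the trigonometric polynomials of degree at most two. So the last determinant depends linearly and injectively on the two third harmonics of $z\cdot\beta(z)$.

These harmonics are fixed multiples of the values of $z\cdot\beta(z)$ at $z=(1,\pm i)$. At those points,
\[
z\cdot\beta(z)=\pm i\det(z,\beta(z))=\pm i\,p(z)/\det F_1.
\]
Hence the coefficient of $\zeta^9$ in $\cW(F\circ k,\zeta,\eta)$ has modulus $J^{3/2}|\ell_p(k,\eta)|$. Here $p\mapsto\ell_p$ is an injective linear map into a fixed finite-dimensional space of polynomial functions on $K\times(S^1)^6$. On such a space, $\iint\log|\ell|\geq\log\sup|\ell|-C$.

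Apply Jensen's inequality on the circle $|\zeta|=r$ and integrate over $(k,\eta)$. The scalars of modulus one lie in $K$, so the mean over this circle is absorbed by the integral over $k$.
\end{proof}

For $r=\tanh T$, define the largest mean decay of a quadric along real circles by
\[
\Theta_T(F)=\int_K\ \sup_{Q\in\cQ}\ \int_{S^1}-\log|Q(F(rk\eta))|\,d\eta\,dk.
\]
It is continuous on $\mathscr F$, and $0\leq\Theta_T\leq4T+C$ by \eqref{eq:Q}.

\begin{corollary}\label{cor:decay}
We have $\Theta_T(F)=o(T)$ as $T\to\infty$ in each of the following cases:
\begin{enumerate}
\item[(i)] $J|p|\neq0$ at the origin;
\item[(ii)] $F=0$, or $dF$ has rank at most one everywhere and $dF(0)\neq0$;
\item[(iii)] $F$ is a projective transformation but not an automorphism of $\B$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) Fix $\varepsilon>0$. Let $\lambda(k)$ be the supremum over $Q\in\cQ$ of the measure of
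\[
\{\eta\in S^1:|Q(F(rk\eta))|\leq e^{-\varepsilon T}\}.
\]
By \eqref{eq:column} and Proposition \ref{prop:jensen}, $\varepsilon T\int\lambda^6\,dk$ is bounded independently of $T$. Thus $\int\lambda\,dk\to0$, while $\Theta_T\leq\varepsilon T+(4T+C)\int\lambda\,dk$.

(ii) The case $F=0$ is trivial. Otherwise, near $0$, the map $F$ factors through a function $\phi$ with $\phi(0)=0$ and $d\phi(0)\ne0$. The span of the entries of $\mathbf m\circ F$ has a basis consisting of $1$ and functions $\phi^{n_j}(1+O(\phi))$ with distinct $n_j>0$. Replace $\cW$ by the determinant of this basis at the corresponding number of points $\zeta k\eta_i$. Its leading coefficient in $\zeta$ is a generalized Vandermonde determinant in the numbers $d\phi(0)(k\eta_i)$. This is a nonzero polynomial in $(k,\eta)$. Jensen's inequality and the argument of (i) apply, with constants depending on $F$.

(iii) Here $1-|F|^2$ is the quotient of a real quadratic polynomial by a bounded positive function. The numerator does not vanish identically on $\partial\B$, since $F$ is not an automorphism. So the spherical means of $D(F,\cdot)$ are bounded. By \eqref{eq:Q}, $-\log|Q\circ F|\leq2D+C$.
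\end{proof}

\section{Equidistribution of totally real surfaces}\label{sec:equi}
This section does not involve $f$. We prove the following.

\begin{proposition}\label{prop:equi}
For every bounded Lipschitz function $\varphi$ on $\Omega$,
\[
|\nu(\varphi)-m(\varphi)|\leq\cE\|\varphi\|,\qquad\cE:=V^CA^{-c}.
\]
\end{proposition}

We may assume that $A$ exceeds a large fixed power of $V$. Put $L=\frac1{20}\log A$. A set is \textit{negligible} if its $\nu$-measure is at most $Ce^{-cL}$.

\subsection{Extrapolating horocycle averages}
For a function $\psi$ on $\Omega$ and a function $\chi$ supported in $[-1,1]$, put
\[
M_t(\psi,\chi)(x)=\int\chi(s)\,\psi(xu_sa_t)\,ds.
\]
The next lemma recovers long averages from much shorter ones. It combines the differential equation of Ratner and Burger \cite{RatnerMixing,Burger} with the approximation of $y^N$ by polynomials of low degree \cite{NR,Carne}.

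\begin{lemma}\label{lem:extra}
For integers $1\leq d\leq N$ there are numbers $b_0,\dots,b_d$ with $\sum|b_j|\leq3^d$ such that, for all $t_0\geq0$,
\[
\Bigl\|\sup_{\|\chi\|_{C^3}\leq1}\Bigl|M_{t_0+N}-\sum_jb_jM_{t_0+j}\Bigr|\Bigr\|_{L^2(\nu)}
\leq C\bigl(e^{-d^2/2N}+3^de^{-t_0/3}\bigr)\|\psi\|_{C^2}.
\]
\end{lemma}

\begin{proof}
First fix $\chi$ supported in $[-2,2]$, with $\|\chi\|_{C^1}\leq1$, and let $\|\psi\|_{C^2}\leq1$. All estimates are in $L^2(\nu)$.

Let $Z$ and $Y$ generate $a_t$ and $u_s$. The Casimir operator is $\mathcal C=Z^2+Z+Y\bar Y$ for a suitable opposite nilpotent $\bar Y$. It is self-adjoint on $L^2(\nu)$ and commutes with $H$. Integration by parts in $s$ gives $M_t(Y\bar Y\psi,\chi)=-e^{-t}M_t(\bar Y\psi,\chi')$. Therefore
\[
M_t''+M_t'-\mathcal CM_t=O(e^{-t}).
\]
Put $r_\pm=-\frac12\pm(\frac14+\mathcal C)^{1/2}$ and factor the left side as $(\partial_t-r_-)(\partial_t-r_+)M_t$. Since $\operatorname{Re}r_-\leq-\frac12$ and $r_+M_0=O(1)$, we get
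\[
M_t'-r_+M_t=O(e^{-t/2}).
\]
On the spectral subspace $\mathcal C<-\frac14$ we have $\operatorname{Re}r_+=-\frac12$, so $M_t=O(e^{-t/3})$ there. On the subspace $\mathcal C>0$ we have $r_+>0$. As $M_t$ is bounded, integrating from $+\infty$ gives the same estimate. Let $\mathcal R$ equal $e^{r_+}$ on the subspace $-\frac14\leq\mathcal C\leq0$ and zero on its complement. Then $0\leq\mathcal R\leq1$, and
\begin{equation}\label{eq:semigroup}
M_{t_0+j}=\mathcal R^jM_{t_0}+O(e^{-t_0/3})\qquad\text{for all }j\geq0.
\end{equation}

Let $\Sigma_N$ be a sum of $N$ independent random signs. Then $y^N$ is the expectation of the Chebyshev polynomial $T_{|\Sigma_N|}(y)$. Discard the event $|\Sigma_N|>d$. This leaves a polynomial $\sum b_jy^j$ within $2e^{-d^2/2N}$ of $y^N$ on $[-1,1]$, with $\sum|b_j|\leq3^d$. Together with \eqref{eq:semigroup}, this proves the estimate for one $\chi$.

To obtain the supremum, write $\chi=\chi_1\sum_n\hat\chi(n)e^{ins}$ with a fixed cutoff $\chi_1$. We have $|\hat\chi(n)|\leq C(1+|n|)^{-3}$ and $\|\chi_1e^{ins}\|_{C^1}\leq C(1+|n|)$. Sum over $n$.
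\end{proof}

\subsection{Nearby sheets}
The lower bound in the next lemma is a weak form of the isolation estimates of \cite{MO}.

\begin{lemma}\label{lem:partner}
Off a negligible set, there is a measurable map $x\mapsto x'=x\exp(w)\in\cY$, with $w=w(x)\in\fr$ and
\[
e^{-240L}\leq|w|\leq Ce^{-L},
\]
which pushes $\nu$ forward to a measure at most $C\nu$.
\end{lemma}

\begin{proof}
Put $\epsilon=e^{-L}$. Let $\Omega_0$ be the set where the injectivity radius is at least a large constant times $\epsilon$. Its complement is negligible by Lemma \ref{lem:thin}. Cover $\Omega_0$ by at most $CV\epsilon^{-8}$ boxes $x_i\exp(\fr_\epsilon)H_\epsilon$, where the subscripts denote $\epsilon$-balls. Choose the centers $c\epsilon$-separated, so that bounded dilates of the boxes have bounded overlap.

Each box meets $\cY$ in finitely many $H$-plaques. The boxes containing just one plaque have total measure at most $CV\epsilon^{-5}/A$, which is negligible. In every other box, order the plaques cyclically. Move each point along $\exp\fr$ to the slightly enlarged next plaque. These moves are uniformly bi-Lipschitz. This gives everything except the lower bound on $|w|$.

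Fix a small absolute $\epsilon_0$. Call $w\in\fr$ a \textit{displacement} at $x$ if $0<|w|\leq\epsilon_0$ and $x\exp(w)\in\cY$. Distinct displacements give disjoint plaques of a fixed size in a bounded ball of $G$. If $x\in\Omega_0$, this ball maps to $\Omega$ with multiplicity at most $C\epsilon^{-8}$. So $x$ has at most $CA\epsilon^{-8}=C\epsilon^{-28}$ displacements.

For $w\neq0$ and $h$ random of radius $t$,
\begin{equation}\label{eq:expand}
\operatorname{Prob}\bigl(|\Ad(h)w|\leq e^t|w|\bigr)\leq Ce^{-t/4}.
\end{equation}
Indeed, the top weight component of $\Ad(k)w$ is a trigonometric polynomial of degree two in $k\in K_H$, of norm comparable to $|w|$.

Let $E$ be the set of points with a displacement $|w|<\epsilon^{240}$. Choose $t$ with $e^{2t}=c\epsilon^{-240}$. If $x\in E$, then with probability at least $\frac12$ the point $y=xh$ has a displacement $w'=\Ad(h^{-1})w$ such that $|\Ad(h)w'|\leq e^{-t}|w'|$. When $x$ has law $\nu$, so does $y$, and $y$ is independent of $h$. Hence \eqref{eq:expand} gives
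\[
\tfrac12\nu(E)\leq\nu(\Omega\setminus\Omega_0)+C\epsilon^{-28}\epsilon^{30}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:equi}}
Let $v\in\fr$ be a unit vector with $\Ad(a_{-t})v=e^{2t}v$. Write $\partial_v$ for the corresponding derivative on $\Omega$. In the first three steps, $\|\varphi\|_{C^3}\leq1$.

\step{1}{Nearby sheets have the same long averages.}
Apply Lemma \ref{lem:extra} with $t_0=\lfloor L/20\rfloor$ and $d=\lfloor L/200\rfloor$. For each integer $t\in[L/3,200L]$, it approximates $M_t(\varphi,\chi)$ with $L^2$ error $Ce^{-cL}$. The approximating function has Lipschitz constant at most $C3^de^{2(t_0+d)}\leq Ce^{L/5}$. Combine this with Markov's inequality and Lemma \ref{lem:partner}. We find an absolute $c_1\in(0,\frac1{10})$ such that, off a negligible set,
\begin{equation}\label{eq:same}
|M_t(\varphi,\chi)(x')-M_t(\varphi,\chi)(x)|\leq Ce^{-c_1L}\|\chi\|_{C^3}
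\end{equation}
for all these $t$ and all $\chi$.

\step{2}{Drift.}
Fix such a point $x$, and put $\varrho=e^{2t}|w|$. Then
\[
x'u_sa_t=xu_sa_t\exp\bigl(\varrho\,\pi(s)v+O(\varrho e^{-t})\bigr).
\]
Here $\pi$ is a polynomial of degree at most four. Its norm is comparable to one, because $\fr$ is irreducible. For $\varrho\leq1$, Taylor's formula and \eqref{eq:same} give
\[
|M_t(\partial_v\varphi,\chi\pi)(x)|\leq C(\varrho+e^{-t})\|\chi\|_\infty+C\varrho^{-1}e^{-c_1L}\|\chi\|_{C^3}.
\]
Fix a smooth $\chi_0$ of integral one. Take $\chi=\chi_0\pi/(\pi^2+\sigma^2)$ with $\sigma=e^{-c_1L/20}$. Then
\[
\|\chi\|_\infty\leq C\sigma^{-1},\qquad\|\chi\|_{C^3}\leq C\sigma^{-4},\qquad\|\chi\pi-\chi_0\|_{L^1}\leq C\sigma^{1/4}.
\]
With $c_2=c_1/80$, we obtain
\begin{equation}\label{eq:window}
|M_t(\partial_v\varphi,\chi_0)(x)|\leq Ce^{-c_2L}
\end{equation}
for all integers $t$ such that $e^{-c_1L/2}\leq\varrho\leq e^{-c_1L/4}$. These $t$ fill an interval of length $c_1L/8$ inside $[L/3,120L]$. The interval depends on $x$.

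\step{3}{Passing to a common time.}
Apply Lemma \ref{lem:extra} to $\partial_v\varphi$, with $d=\lfloor c_2L/4\rfloor$ and $t_0+N=t_*:=\lfloor200L\rfloor$. Do this for every integer $t_0\in[L/3,120L]$. Off a negligible set, all the errors are at most $Ce^{-cL}$. For each $x$, choose $t_0$ at the start of its interval. Then \eqref{eq:window} gives $|M_{t_*}(\partial_v\varphi,\chi_0)(x)|\leq Ce^{-cL}$. Integrating over $x$ yields
\[
|\nu(\partial_v\varphi)|\leq CA^{-c}.
\]

\step{4}{From almost invariance to equidistribution.}
The measure $\nu$ is $H$-invariant, and finitely many $H$-conjugates of $v$ span $\fr$. The last estimate therefore holds for every unit vector of $\mathfrak g$. So the Laplacian $\mathcal L$ of $\Omega$ satisfies $|\nu(\mathcal L\varphi)|\leq CA^{-c_3}\|\varphi\|_{C^4}$ for some $c_3>0$.

Now let $\|\varphi\|\leq1$ and $\varphi_s=e^{s\mathcal L}\varphi$. Local parabolic estimates on $G$ give
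\[
\|\varphi_s\|_{C^4}\leq C(1+s^{-2}),\qquad\|\varphi_s-\varphi\|_\infty\leq C\sqrt s.
\]
By Lemma \ref{lem:thin}, they also give $|\varphi_s-m(\varphi)|\leq CVe^{Cb}e^{-cs/V^2}$ for $s\geq1$. Integrate $\frac{d}{ds}\nu(\varphi_s)=\nu(\mathcal L\varphi_s)$ from $s=A^{-c_3/2}$ to $s=A^{c_3/2}$. Discarding the negligible set $\{b\geq L\}$ completes the proof. \qed

\section{Almost invariant weights carry little energy}\label{sec:weights}
In this section we confront equidistribution with the Wronskian at bounded distances. The result, Proposition \ref{prop:small}, is uniform in $X$, $f$ and $\nu$.

\begin{definition}
Let $0<\theta\leq1$. A \textit{$\theta$-weight} is a function $g^2$ on $X$, with $g\geq0$ bounded and Lipschitz, such that
\[
\int g^2\,dm=1,\qquad\int|\nabla g|^2\,dm\leq\theta,\qquad\cE\|g^2\|\leq\theta.
\]
\end{definition}

Proposition \ref{prop:equi} gives the following properties of a $\theta$-weight.
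\begin{enumerate}
\item[(a)] We have $\int g^2\varphi\,d\nu=\int g^2\varphi\,dm+O(\theta\|\varphi\|)$.
\item[(b)] For $h$ in a fixed compact subset of $G$, the function $|g^2(xh)-g^2(x)|$ has integral $O(\sqrt\theta)$ for both $m$ and $\nu$.
\item[(c)] Let $h$ be random of a fixed radius. Let $W$ be a function on $\cY$ with $|W(xh)-W(x)|\leq M$ whenever $g(x)+g(xh)>0$. Then $W(xh)-W(x)$ has mean $O(M\sqrt\theta)$ for $g^2\nu$.
\end{enumerate}
For (b), use $\|g(\cdot\,h)-g\|_2=O(\|\nabla g\|_2)$. Property (c) follows from (b) by the symmetry $(x,h)\mapsto(xh,h^{-1})$.

\subsection{Where the map is almost an isometry}
Put $\delta=-\log J$. It is positive everywhere, because $J=1$ at one point would make $f$ an automorphism by the Carath\'eodory--Cartan theorem. Where $J\ne0$, we normalize $f_x$ so that $df_x(0)$ is positive Hermitian. This also fixes $\gamma_{\tilde x}$.

\begin{lemma}\label{lem:local}
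Given $R\geq1$, the following hold on the ball of radius $R$ about $x$ whenever $\delta(x)$ is small enough in terms of $R$.
\begin{enumerate}
\item[(i)] $|\nabla\log\delta|+|\Delta\log\delta|\leq C$.
\item[(ii)] $f_x(z)=z+O(e^{CR}\delta(x))$ and $\gamma_{\tilde xh}=\gamma_{\tilde x}h\bigl(1+O(e^{CR}\delta(x))\bigr)$, for $z=h0$ with $h\in G$ and $d(0,z)\leq R$.
\end{enumerate}
Moreover, there is an absolute $\epsilon_1>0$ with the following property.
\begin{enumerate}
\item[(iii)] If $\delta(x)\leq\epsilon_1$, and $|p|\leq\epsilon_1\delta$ on half of the unit ball about $x$ in $\B$, then $\Delta\log\delta(x)\geq\frac12$.
\end{enumerate}
\end{lemma}

\begin{proof}
By normal families, $f_x\to\id$ as $\delta(x)\to0$. The squared singular values of $df$ are at most one and have product $e^{-\delta}$. Hence $(1-\delta)\omega\leq f^*\omega\leq\omega$ and $0\leq2-\en\leq\delta$. From
\begin{equation}\label{eq:J}
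J=|\det f'(z)|^2\Bigl(\frac{1-|z|^2}{1-|f(z)|^2}\Bigr)^3
\end{equation}
we get $\Delta\delta=3(2-\en)\in[0,3\delta]$. Harnack's inequality and the interior gradient estimate give (i).

On a ball of fixed radius, $f_x$ therefore preserves distances up to $O(\delta(x))$. By the distance formula, the holomorphic function
\[
z\longmapsto\frac{1-\langle f_x(z),f_x(z')\rangle}{1-\langle z,z'\rangle}
\]
has modulus $1+O(\delta(x))$. It equals $1$ at $z=0$. So it is $1+O(\delta(x))$ on a smaller ball, by the Borel--Carath\'eodory inequality. Letting $z'$ run through a basis shows that $f_x$ is within $O(\delta(x))$ of a unitary map, and hence of the identity. This is (ii) for bounded $R$. The general case follows by chaining $O(R)$ unit steps and using (i).

Suppose that (iii) fails along a sequence with $\epsilon_1\to0$. By (ii), we may assume that $(f_x-\id)/\delta(x)$ converges to a holomorphic vector field $\xi$ on $\B$, with $\xi(0)=0$. The Wronskian is projectively covariant. So the hypothesis implies that $\det(v,d^2\xi(v,v))=0$ for all $v$ on a set of positive measure, and therefore everywhere. Thus $\partial_i\partial_j\xi_k=\lambda_i\delta_{jk}+\lambda_j\delta_{ik}$, with Kronecker symbols on the right. Comparing third derivatives shows that the $\lambda_i$ are constant. Hence $\xi=Nz+\lambda(z)z$ with $N$ and $\lambda$ linear.

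By \eqref{eq:J}, the functions $\delta/\delta(x)$ converge smoothly to $u/(1-|z|^2)$, where
\[
u=-2\operatorname{Re}\bigl(\tr N+3\lambda(z)+\langle(3N-\tr N)z,z\rangle\bigr).
\]
We have $u(0)=1$. After a rotation, $u=1-2a\operatorname{Re}z_1+\langle Bz,z\rangle$ with $a\geq0$, $B$ Hermitian and $\tr B=1$. Also $u\geq0$ on $\B$. This forces $B_{22}\geq-1$, so $B_{11}\leq2$. Evaluating $u$ at $(1/\sqrt2,0)$ then gives $a^2\leq2$. Consequently
\[
\Delta\log\delta(x)\longrightarrow2+\tr B-a^2\geq1,
\]
a contradiction.
\end{proof}

\begin{proposition}\label{prop:isometric}
There are absolute constants $\delta_1,\theta_1>0$ such that no $\theta_1$-weight is supported in $\{\delta\leq\delta_1\}$.
\end{proposition}

\begin{proof}
We choose a large $R$, then $M=e^{C_1R}$ with $C_1$ a large absolute constant, then $T$ large in terms of $M$, and finally $\delta_1,\theta_1$ small. Terms written $o(1)$ tend to zero with $\delta_1,\theta_1$. The constants $C$ do not depend on $R,M,T$.

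Suppose that $g^2$ is such a weight. We compute probabilities with $x$ distributed according to $g^2\nu$, which has mass $1+o(1)$. We have no useful lower bound on $\delta$, so every estimate must be made relative to $\delta$.

\step{1}{The function $\log\delta$ moves slowly.}
By \eqref{eq:green}, $\langle u,u-S_tu\rangle\leq t\|\nabla u\|_2^2$ in $L^2(X,m)$. Apply this for $1\leq t\leq T$ to $u=g$ and to $u=g\exp(ict^{-1}\log\delta)$. For small $c$, the phase of the latter changes by at most one over distance $2t$. We obtain, for $h$ random of radius $t$,
\begin{equation}\label{eq:slow}
\mathbb E\,|\log\delta(xh)-\log\delta(x)|^2\leq Ct+o(1).
\end{equation}
This holds first for $g^2m$, and then for $g^2\nu$ by (a). Use \eqref{eq:slow} at boundedly many equally spaced times in $[1,T]$, and Lemma \ref{lem:local}(i) in between. For $k$ uniform in $K_H$, we get
\begin{equation}\label{eq:path}
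\max_{0\leq t\leq T}\delta(xka_t)\leq e^{T/2}\delta(x)\qquad\text{with probability at least }1-C/T.
\end{equation}

\step{2}{The image stays within $O(\delta)$ of the real plane.}
Let $\bar q_x$ be the class of $q_x$ in $\operatorname{Sym}^2(\C^3)^*/\C q_0\cong\fr\otimes\C$. Using a $K_H$-invariant norm, put
\[
N(x)=e^{-U(x)}|\bar q_x|,\qquad W=U+\log\max(N,M\delta).
\]
Since $Q_x\in\cQ$, the norm of $q_x$ is comparable to $e^{U(x)}$. The $G$-orbit of $[q_0]$ is an embedded submanifold of the space of conics. Hence, when $N(x)$ is small,
\begin{equation}\label{eq:pinned}
U(x)+d\bigl(f(\tilde x0),P'\bigr)\leq CN(x).
\end{equation}
For $h$ of radius $R$, Lemma \ref{lem:local}(ii) gives, up to a unit scalar,
\[
\bar q_{xh}=\bar q_x\circ h+O\bigl(e^{CR}\delta(x)e^{U(x)}\bigr).
\]
In particular, $W$ has bounded increments, and (c) applies to it.

Suppose that $N(x)\geq M\delta(x)$. Then the error above is at most half of the main term. The top weight component of $\bar q_x\circ k$ is a trigonometric polynomial of norm comparable to $|\bar q_x|$. So the mean of $W(xh)-W(x)$ over $h$ is at least $2R-C\geq R$.

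Suppose instead that $N(x)<M\delta(x)$. Then $U(x)\leq1$ by \eqref{eq:pinned}, and so
\[
W(xh)-W(x)\geq\log\delta(xh)-\log\delta(x)-1.
\]
Now (c) and \eqref{eq:slow} give $R\operatorname{Prob}(N\geq M\delta)\leq C\sqrt R+o(1)$. Thus
\begin{equation}\label{eq:N}
N(x)<M\delta(x)\qquad\text{with probability at least }1-C/\sqrt R.
\end{equation}
By (b), the same holds at $y=xka_T$.

\step{3}{Real circles are mapped close to conics.}
Suppose that \eqref{eq:path} holds and that \eqref{eq:N} holds at both $x$ and $y=xka_T$. Put $r=\tanh T$, $z=ka_T0$ and $\vartheta=MTe^{T/2}\delta(x)$. We claim that
\begin{equation}\label{eq:conic}
Q_x(f_x(z))=(1-r^2)\bigl(1+O(\vartheta)\bigr).
\end{equation}
By Lemma \ref{lem:local}(ii), the image of the geodesic from $x$ to $y$ has speed $1+O(\delta)$ and curvature $O(\delta)$ at each point. Its endpoints are therefore at distance $2T+O(\vartheta)$. Together with \eqref{eq:basic} and \eqref{eq:pinned}, this proves \eqref{eq:conic} for the moduli.

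For the arguments, lift the two image points to $s=a+ib$ and $s'=a'+ib'$. Here $a,b,a',b'$ lie in the real span of $P'$, with $\hh(a,a)=-1$ and $\hh(a,b)=0$, and likewise for $s'$. By \eqref{eq:pinned}, the vectors $b,b'$ have length $O(\vartheta)$. So $\hh(s',s)=\hh(a',a)(1+O(\vartheta))$. The numbers $q(s,s)$ and $q(s',s')$ are real and negative, and
\[
Q_x(f_x(z))=\frac{q(s',s')\,\hh(s,s)^2}{q(s,s)\,\hh(s',s)^2}.
\]
This proves the claim.

Take six independent directions and apply \eqref{eq:column} to $Q_x-(1-r^2)$. Since $1-r^2\leq4e^{-2T}$, we get, for $T$ large,
\begin{equation}\label{eq:Wsmall}
|\cW(f_x,r,\eta)|\leq e^{-T}\delta(x)\qquad\text{with probability at least }1-C/\sqrt R.
\end{equation}

\step{4}{The contradiction.}
Put
\[
\Xi(x)=\int\log\max\bigl(|\cW(f_x,r,\eta)|/\delta(x),\,e^{-T}\bigr)\,d\eta.
\]
As $\cW(\id,r,\eta)=0$, Lemma \ref{lem:local}(ii) gives $-T\leq\Xi\leq CT$.

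Near the support of $g$, the Lipschitz constant of $\Xi$ is bounded in terms of $T$ alone. Indeed, $f_{xh}$ is obtained from $f_x$ by an operation that is smooth in $(h,f_x)$ and fixes $\id$ for every $h$. Its derivative in $h$ is therefore $O(\delta(x))$ on compact sets.

By (a) and \eqref{eq:Wsmall},
\[
\int g^2\,\Xi\,dm\leq-T+CT/\sqrt R+o(1).
\]
By Markov's inequality, the $K$-average of $\Xi$ is at most $-T/2$ off a set of $g^2m$-measure $C/\sqrt R$. Off this set, Proposition \ref{prop:jensen} gives $|p|\leq Ce^{-T/2}\delta\leq\epsilon_1\delta$. By (b) and Markov's inequality again, the hypothesis of Lemma \ref{lem:local}(iii) holds off a set of measure $C/\sqrt R$. Hence
\[
\frac12-\frac C{\sqrt R}\leq\int g^2\Delta\log\delta\,dm=-2\int g\,\nabla g\cdot\nabla\log\delta\,dm\leq C\sqrt{\theta_1}.
\]
This is false for $R$ large and $\theta_1$ small.
\end{proof}

\subsection{General weights}

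\begin{proposition}\label{prop:small}
For every $\varepsilon>0$ there is $\theta>0$, depending only on $\varepsilon$, such that every $\theta$-weight satisfies $\int g^2\en\,dm\leq\varepsilon$.
\end{proposition}

\begin{proof}
Otherwise there are data $(X_n,f_n,\nu_n)$ and $\theta_n$-weights $g_n^2$, with $\theta_n\to0$, that violate the conclusion. Push $g_n^2m$ forward to $\mathscr F$ by $x\mapsto(f_n)_x$. Pass to a weak limit $\mu$. It is $G$-invariant by (b), and $\int\en\,d\mu\geq\varepsilon$.

We first show that $\mu\{\id\}=0$. Suppose not. Multiply $g_n$ by a function of $\log\delta$ that equals one on $\{\delta\leq\delta_1e^{-\ell}\}$ and vanishes on $\{\delta\geq\delta_1\}$. By Lemma \ref{lem:local}(i), its gradient can be taken at most $C/\ell$. For large $n$, the product has squared norm at least $\mu\{\id\}/2$. For $\ell$ large and then $n$ large, its normalized square is a $\theta_1$-weight. This contradicts Proposition \ref{prop:isometric}.

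The functions $\en$ and $J$, and the squared $L^2$ norm of $p$, are real analytic along $G$-orbits. Since $\mu$ is invariant, for almost every $F$ each of them is either nonzero at the origin or identically zero. So $\mu$-almost every $F$ falls under Corollary \ref{cor:decay}. By dominated convergence, $\int\Theta_T\,d\mu=o(T)$.

Fix $T$ and apply (c) to $U$. By \eqref{eq:basic}, with $r=\tanh T$,
\[
\int g_n^2\int_{S^1}D((f_n)_x,r\eta)\,d\eta\,d\nu_n
\leq\int g_n^2\sup_{Q\in\cQ}\int_{S^1}-\log|Q((f_n)_x(r\eta))|\,d\eta\,d\nu_n+o(1).
\]
The functions multiplying $g_n^2$ have Lipschitz norms bounded in terms of $T$. Use (a) and let $n\to\infty$. The right side tends to $\int\Theta_T\,d\mu$. By \eqref{eq:green} and the invariance of $\mu$, the left side tends to $(\log\cosh T)\int\en\,d\mu$. Letting $T\to\infty$ gives $\int\en\,d\mu=0$, a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
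We first convert Proposition \ref{prop:small} into a large deviation estimate. We then show that the quadric term in \eqref{eq:basic} has exponentially small drift, uniformly in the quadric. Put $r=\tanh T$ and $r'=\tanh(T+1)$.

\subsection{Most long geodesics are contracted}

\begin{lemma}\label{lem:deviation}
There is an absolute $C_0$ such that, if $T\geq C_0$ and $\cE\leq e^{-C_0T}$, then
\[
m\{x:D(f_x,a_T0)\geq T/50\}\leq2e^{-cT}.
\]
\end{lemma}

\begin{proof}
Take $\varepsilon=1/400$, let $\theta\leq1$ be given by Proposition \ref{prop:small}, and put $\alpha=\theta/2$. Let $\psi_s=e^{s(\Delta+\alpha\en)}1$ on $X$. Then $1\leq\psi_s\leq e^{2\alpha s}$, and $|\nabla\psi_s|\leq Ce^{2\alpha s}$ by local parabolic estimates. For $s\leq2T$, we claim that
\[
\tfrac12\tfrac d{ds}\|\psi_s\|_2^2=\alpha\int\en\psi_s^2\,dm-\|\nabla\psi_s\|_2^2\leq\alpha\varepsilon\|\psi_s\|_2^2.
\]
If $\|\nabla\psi_s\|_2^2\geq\theta\|\psi_s\|_2^2$, the middle expression is nonpositive, since $\en\leq2$. Otherwise $\psi_s^2/\|\psi_s\|_2^2$ is a $\theta$-weight for $C_0$ large, and Proposition \ref{prop:small} applies. This proves the claim, so $\|\psi_s\|_2\leq e^{\alpha\varepsilon s}$.

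The function $D=D(f_x,\cdot)$ satisfies $\Delta D=\en$ and $|\nabla D|^2\leq\en$. Thus $\Delta e^{\alpha D/2}\leq\alpha\en\,e^{\alpha D/2}$. Let $B_s$ be the Brownian motion from $0$ with generator $\Delta$. Then
\[
\exp\Bigl(\frac\alpha2D(B_s)-\alpha\int_0^s\en(B_t)\,dt\Bigr)
\]
is a supermartingale starting at one. By Cauchy--Schwarz and the Feynman--Kac formula, $\mathbb E\,e^{\alpha D(B_s)/4}\leq\psi_s(x)^{1/2}$.

At time $s=2T$, the motion lies outside the ball of radius $2T$ with probability at least $\frac12$, because its radial drift is at least $2$. Its law is $K$-invariant. The function $e^{\alpha D/4}$ is subharmonic, so its spherical means increase. Hence
\[
\int e^{\alpha D(f_x,a_T0)/4}\,dm(x)\leq2\|\psi_{2T}\|_2^{1/2}\leq2e^{\alpha\varepsilon T}.
\]
Markov's inequality gives the lemma with $c=\alpha/400$.
\end{proof}

\subsection{Cancellation along real circles}
Define
\[
\Lambda(F,Q)=\int_{S^1}\bigl(\log|Q(F(r'\eta))|-\log|Q(F(r\eta))|\bigr)\,d\eta.
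\]
The integrand is bounded by $C$, since $\log|Q\circ F|$ is $C$-Lipschitz.

\begin{lemma}\label{lem:cancel}
Under the hypotheses of Lemma \ref{lem:deviation},
\[
\int\sup_{Q\in\cQ}|\Lambda(f_x,Q)|\,dm(x)\leq Ce^{-cT}.
\]
\end{lemma}

\begin{proof}
Fix $F$ and $Q$, and expand $\log(Q\circ F)=\sum_{j\geq1}\Phi_j$ into homogeneous polynomials. Its imaginary part is bounded by \eqref{eq:Q}. Therefore $\sum\|\Phi_j\|^2\leq C$, with norms taken in $L^2(\partial\B)$ for the probability measure.

The homogeneous polynomials of degree $j$ form an irreducible $K$-module of dimension $j+1$, with reproducing kernel $(j+1)\langle z,z'\rangle^j$. These modules are pairwise inequivalent. Schur orthogonality gives
\[
\int_K|\Lambda(F\circ k,Q)|^2\,dk\leq\sum_{j\geq1}(r'^j-r^j)^2\|\Phi_j\|^2\iint_{S^1\times S^1}\langle\eta,\eta'\rangle^j\,d\eta\,d\eta'.
\]
The last integral is at most $Cj^{-1/2}$, and $r'^j-r^j\leq\min(1,j(1-r))$. Thus
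\begin{equation}\label{eq:schur}
\int_K|\Lambda(F\circ k,Q)|^2\,dk\leq C(1-r)^{1/2}\leq Ce^{-T}.
\end{equation}

Choose an $e^{-3T/50}$-net $\cQ'$ in $\cQ\subset\C^5$, with at most $Ce^{3T/5}$ elements. By \eqref{eq:schur},
\[
\int_K\max_{Q\in\cQ'}|\Lambda(F\circ k,Q)|\,dk\leq Ce^{-T/5}.
\]
Consider a direction with $D(F,rk\eta)\leq T/50$. By \eqref{eq:Q}, every $Q\in\cQ$ has modulus at least $ce^{-2T/50}$ at both $F(rk\eta)$ and $F(r'k\eta)$. Replacing $Q$ by a nearest element of $\cQ'$ changes the integrand there by at most $Ce^{-T/50}$. In the other directions the change is at most $C$. Take $F=f_x$, integrate over $x$, and apply Lemma \ref{lem:deviation}.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:rigid}}
\begin{proof}
Let $T\geq C_0$ and suppose that $\cE\leq e^{-C_0T}$. Average \eqref{eq:basic} over $\nu$ at the radii $T+1$ and $T$, and subtract. This gives
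\[
\iint\bigl(D(f_x,r'\eta)-D(f_x,r\eta)\bigr)\,d\eta\,d\nu
=-\int\Lambda(f_x,Q_x)\,d\nu\leq\int\sup_{Q\in\cQ}|\Lambda(f_x,Q)|\,d\nu.
\]
The integrands at the two ends are defined on all of $\Omega$ and have Lipschitz norm at most $e^{CT}$. By Proposition \ref{prop:equi}, we may replace $\nu$ by $m$ at a cost of $e^{CT}\cE$. By \eqref{eq:green}, the left side becomes
\[
\bar\en\,\bigl(\log\cosh(T+1)-\log\cosh T\bigr)\geq\bar\en/2.
\]
Lemmata \ref{lem:energy} and \ref{lem:cancel} now give
\[
c/V\leq Ce^{-cT}+e^{CT}\cE.
\]
Take $T$ to be a large absolute multiple of $\log V$. Then either this inequality or the failure of our supposition yields $\cE\geq V^{-C}$. Since $\cE=V^CA^{-c}$, we conclude that $A\leq V^C$.

This holds for every finite family of $\rho$-real surfaces, which proves Theorem \ref{thm:rigid}. Proposition \ref{prop:period} then gives the area bound in Theorem \ref{thm:main}. A totally real surface has curvature $-1/4$, so its area is at least $8\pi$ by Gauss--Bonnet. This gives the bound on their number.
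\end{proof}

\appendix
\renewcommand{\thesection}{\Roman{section}}
\section{Proofs of Lemmata \ref{lem:thin} and \ref{lem:energy}}\label{appendix}

\begin{proof}[Proof of Lemma \ref{lem:thin}]
By the Margulis lemma, the group of each component of the thin part fixes a point of $\partial\B$. The gradient of a Busemann function at that point descends to a unit vector field $\xi$ on the component. The curvature is at most $-1/4$. So $\xi$ has divergence at least $\frac12$, and the same is true of its tangential part along any totally geodesic surface.

Put $\chi=\min\bigl(1,(b-r)_+/4\bigr)$ for $r\geq0$. Apply the divergence theorem to $\chi\xi$ on $X$ or on one of the surfaces. It gives $\int\chi\leq2\int|\nabla\chi|$. Hence the measure of $\{b\geq r+4\}$ is at most half that of $\{b\geq r\}$, for both $m$ and $\nu$.

The bound on the injectivity radius holds because conjugation by an element moving $0$ a distance $b$ distorts lengths in $G$ by at most $Ce^{Cb}$.

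Finally, a finite-volume manifold of dimension at least three with pinched negative curvature has spectral gap at least $cV^{-2}$, where $c$ depends only on the dimension and the curvature bounds \cite{Schoen,Dodziuk}. Combining this with the Poincar\'e inequality on the fibers $K$ gives the same bound for $\Omega$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:energy}]
The bundle $f^*K_\B$ descends to $X$, and its Chern form $\frac3{4\pi}f^*\omega$ is bounded. Take Siegel coordinates $\operatorname{Im}z_2>|z_1|^2$ at a cusp. The rotational parts of the cusp group preserve a lattice in $\C$. So $(dz_1\wedge dz_2)^{12}$ is invariant, and its norm is a power of $\operatorname{Im}z_2-|z_1|^2$.

Thus $K_X^{12}$ has a metric making these sections of constant norm near the cusps. Its Chern form represents an integral class with compact support. That form differs from $\frac9\pi\omega$ by the differential of a bounded one-form. As $X$ is complete and of finite volume, Stokes' theorem shows that
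\[
\frac{27}{4\pi^2}\int_Xf^*\omega\wedge\omega=\frac{27}{4\pi^2}\,V\bar\en
\]
is an integer. It is positive because $f$ is not constant.
\end{proof}

\end{document}
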